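\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ima}{\operatorname{Im}}

\title{A global compact attractor for the defocusing NLS with potential, without radial symmetry}
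\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation $i\partial_tu+\Delta u=Vu+|u|^{p-1}u$ on $\R^d$, where $d\ge3$, the power is mass-supercritical and energy-subcritical, and the short-range potential $V$ may have bound states. For $d\ge5$ we prove that there is one compact subset of $H^1$ that attracts every $H^1$ solution once a free wave has been subtracted. Tao proved this for radial data and potentials in dimensions $d\ge11$. For $d=3,4$ such a set need not exist. There we prove convergence in $\dot H^1$ to a compact set that depends only on the mass and lies in a ball independent of the data. No symmetry is assumed. The main tool is an incoming/outgoing decomposition on receding half-spaces. It localizes the kinetic energy of the non-radiating part of the solution, and localized virial identities then give compactness and the universal bounds.
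\end{abstract}

\section{Introduction}

This paper concerns the large-time behavior of solutions to the defocusing nonlinear Schr\"odinger equation with potential
\begin{equation}\label{eq:nls}
\begin{cases}
i\partial_tu+\Delta u=Vu+|u|^{p-1}u,\\
u(0)=u_0\in H^1(\R^d).
\end{cases}
\end{equation}
We assume throughout that
\begin{equation}\label{eq:range}
d\ge3,\qquad 1+\frac4d<p<1+\frac4{d-2},
\end{equation}
and that $V\in C^1(\R^d;\R)$ satisfies, for some $\eta>0$,
\begin{equation}\label{eq:V}
|V(x)|+\langle x\rangle|\nabla V(x)|\lesssim\langle x\rangle^{-2-\eta}.
\end{equation}
There is no condition on the sign, size, symmetry or spectrum of $V$. The case $d=p=3$ is the Gross--Pitaevskii equation with a trap that vanishes at infinity.

The mass and the energy,
\[
M(u)=\int|u|^2\dd x,\qquad
E(u)=\int\Bigl(\frac12|\nabla u|^2+\frac12V|u|^2+\frac1{p+1}|u|^{p+1}\Bigr)\dd x,
\]
are conserved. Every solution is therefore global and bounded in $H^1$. We ask what remains of a large solution after its dispersive part has left. Two notions are needed to formulate the answer.

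\begin{definition}[Radiation states]
The radiation states $u_\pm\in H^1$ of a solution $u$ are the weak $H^1$ limits of $e^{-it\Delta}u(t)$ as $t\to\pm\infty$. They always exist (Lemma~\ref{lem:duhamel}). We write
\[
w(t)=u(t)-e^{it\Delta}u_+.
\]
\end{definition}

\begin{definition}[Trapped solutions]
A solution $v$ of \eqref{eq:nls} is \emph{trapped} if
\[
\lim_{R\to\infty}\sup_{t\in\R}\|\nabla v(t)\|_{L^2(|x|\ge R)}=0.
\]
We denote by $K\subset H^1$ the set of initial data of trapped solutions, and put $K_\mu=\{f\in K:M(f)\le\mu\}$. These sets are invariant under the flow.
\end{definition}

We first recall what is known. When $V=0$, Ginibre and Velo \cite{GV85} proved that $w(t)\to0$ in $H^1$. When $-\Delta+V$ has a negative eigenvalue, there are standing waves \cite{RW88}, and scattering fails. The soliton resolution conjecture then predicts that $w(t)$ approaches the set of standing waves, at least generically. For small data, theorems of this kind go back to Soffer and Weinstein \cite{SW90}; see \cite{GNT04} for the energy space.

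For large data, the known theorems describe $w$ less precisely. Tao \cite{T04} treated bounded radial solutions of the focusing cubic equation on $\R^3$ and showed that $w$ is smooth and decaying, up to an error that vanishes in $\dot H^1$. In dimensions $d\ge5$ he then constructed an attractor that is compact up to translations and superposition \cite{T07}. That attractor depends on the size of the solution, and the construction uses a double Duhamel integral that diverges for $d\le4$. Liu and Soffer \cite{LS} (for radial data) and Soffer and Wu \cite{SWu} (for spatially localized interactions) decomposed solutions of very general equations into a free wave and a weakly localized part. Scattering in spacetime cones is studied in \cite{HJW26}.

For \eqref{eq:nls}, Tao found a stronger phenomenon: the attractor does not depend on the size of the solution.

\begin{theorem}[Tao \cite{T08}]\label{thm:tao}
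Let $d\ge11$, let $p$ satisfy \eqref{eq:range}, and let $V\in C_c^\infty$ be real and radial. There is a compact set of radial functions in $H^1$ to which $w(t)$ converges in $H^1$, as $t\to\infty$, for every radial solution of \eqref{eq:nls}.
\end{theorem}

The formal virial computation in \cite{T08} suggests that the natural range is $d\ge5$. Dimensions below eleven, and nonradial data in any dimension, were left open there, and we know of no later solution. Our first theorem settles both questions.

\begin{theorem}[Global compact attractor]\label{thm:high}
Assume \eqref{eq:range}, \eqref{eq:V} and $d\ge5$. Then $K$ is compact in $H^1$, and it is the union of all orbits that are precompact in $H^1$. Every solution of \eqref{eq:nls} satisfies
\[
\lim_{t\to\infty}\dist_{H^1}\bigl(u(t)-e^{it\Delta}u_+,\,K\bigr)=0.
\]
\end{theorem}

The restriction $d\ge5$ cannot be removed. We include the following elementary observation for completeness and claim no novelty for it.

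\begin{proposition}[Obstruction in low dimensions]\label{prop:sharp}
Let $d\in\{3,4\}$ and assume \eqref{eq:range}. If $V\in C_c^\infty$ and $-\Delta+V$ has a negative eigenvalue, then $K$ contains standing waves of arbitrarily large mass.
\end{proposition}

This obstruction involves only the mass. At the level of the energy we obtain a result in all dimensions, including the physical one.

\begin{theorem}[Attractor in the energy norm]\label{thm:low}
Assume \eqref{eq:range} and \eqref{eq:V}.
\begin{enumerate}
\item There is $C_0=C_0(d,p,V)$ such that $\|\nabla f\|_2+\|f\|_{p+1}\le C_0$ for all $f\in K$.
\item For every $\mu\ge0$, the set $K_\mu$ is compact in $\dot H^1$.
\item Every solution of \eqref{eq:nls} satisfies
\[
\lim_{t\to\infty}\dist_{\dot H^1}\bigl(u(t)-e^{it\Delta}u_+,\,K_{M(u)}\bigr)=0.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[All but a bounded amount is radiated]\label{cor:rad}
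Assume \eqref{eq:range} and \eqref{eq:V}. There is $C=C(d,p,V)$ such that every solution satisfies $|E(u)-\frac12\|\nabla u_+\|_2^2|\le C$. If $d\ge5$, then also $0\le M(u)-M(u_+)\le C$.
\end{corollary}

\begin{remark}
The same statements hold as $t\to-\infty$. We do not determine whether $K$ consists of standing waves. For $d=3,4$ we also do not decide whether $w(t)$ is precompact in $L^2$, or whether all of $K$ is precompact in $\dot H^1$.
\end{remark}

\subsection{Outline of the proof}

The method comes from X.~Liu's classification of threshold solutions for the mass-critical inhomogeneous NLS \cite{Liu26}. That work builds on Killip, Li, Visan and Zhang \cite{KLVZ09}, and incoming/outgoing decompositions go back to Enss \cite{E78}. We take three ideas from \cite{Liu26}.
\begin{enumerate}
\item Far from the origin, and without symmetry, the outgoing part of the solution is computed from the future and the incoming part from the past.
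\item The nonlinearity in an expanding interior region is never estimated. The equation replaces it by a commutator in divergence form, whose derivatives fall on a rapidly decaying kernel.
\item The resulting localization of kinetic energy controls the errors in a truncated virial identity.
\end{enumerate}

In \cite{Liu26} the solution is almost periodic, and a coefficient $|x|^{-b}$ makes the exterior nonlinearity integrable in time. Here the solution radiates and the nonlinearity is translation invariant, so the exterior term requires a different argument.

We first show that $|u|^{p-1}$ is small in $L^{d/2}(|x|\ge R)$, uniformly in time. A bubble escaping to spatial infinity would solve the equation with $V=0$ and would emit no radiation, which contradicts \cite{GV85}. Thus the exterior nonlinearity acts as a small critical potential.

Next we work on half-spaces $\{x\cdot e\ge\lambda L(t)\}$ that recede slightly faster than $|t|^{1/2}$. We split $\partial_eu$ according to the sign of $\xi\cdot e$, with a frequency threshold comparable to the speed of the boundary. This bounds the endpoint Strichartz norm of $\partial_eu$ on one half-space by a constant plus a small multiple of the same norm on a slightly larger one. An iteration through infinitely many half-spaces closes the estimate, globally in time. Averaging over $e$ gives
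\begin{equation}\label{eq:intro-loc}
\lim_{R\to\infty}\limsup_{t\to\infty}\|\nabla w(t)\|_{L^2(|x|\ge R)}=0.
\end{equation}
No double Duhamel integral is used, which is why \eqref{eq:intro-loc} holds for $d=3,4$. Normal derivatives on moving half-spaces were also used by Yang, Zhang and Liu \cite{YZL26}, to prove decay of the kinetic energy in $|x|>ct$ for a threshold problem for the planar cubic--quintic equation.

Finally we use the virial identity three times. It bounds the energy of trapped solutions, it upgrades weak limits of $w(t_n)$ to strong ones, and for $d\ge5$ it bounds the mass. The first and third uses follow Tao \cite{T08}, including the weight $|x|^4$ and Hardy's inequality. We truncate that weight so that it stays convex, and then no rate of spatial decay is needed. For $d\ge5$, low frequencies are controlled by the double Duhamel argument of \cite{CKSTT08,T07}.

\subsection{Organization of the paper}

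Section~\ref{sec:prelim} contains notation and standard facts. Section~\ref{sec:conc} excludes concentration at spatial infinity. The exterior estimate is proved in Section~\ref{sec:ext}. Section~\ref{sec:kin} derives \eqref{eq:intro-loc} and carries out the virial arguments. The results stated above are proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\|\cdot\|_r$ for the norm of $L^r(\R^d)$, and set
\[
2^*=\frac{2d}{d-2},\qquad 2_*=\frac{2d}{d+2},\qquad \cN(u)=Vu+|u|^{p-1}u.
\]
Condition \eqref{eq:range} says that $2<d(p-1)/2<2^*$. It implies $p+1<2^*$ and $\frac{p+1}{p-1}>\frac d2$. By \eqref{eq:V} and H\"older's inequality,
\begin{equation}\label{eq:Vform}
\int\bigl(|V|+|x||\nabla V|\bigr)|f|^2\dd x\lesssim\|f\|_{p+1}^2.
\end{equation}
A solution is \emph{$A$-bounded} if $\sup_t\|u(t)\|_{H^1}\le A$. Implicit constants depend on $d,p,V$, and also on $A$ whenever such a bound has been fixed. A constant is \emph{universal} if it depends only on $d,p,V$. The operator $P_{\le N}$ is a smooth Fourier cutoff to $|\xi|\le2N$ whose symbol is real and equals one for $|\xi|\le N$.

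\subsection{Linear estimates and the Cauchy problem}

We use the dispersive estimate $\|e^{it\Delta}f\|_{q'}\lesssim|t|^{-d(1/q-1/2)}\|f\|_q$ for $1\le q\le2$. By density it gives, for $f\in H^1$,
\begin{equation}\label{eq:freedecay}
e^{it\Delta}f\to0\quad\text{in }L^{p+1}\text{ and in }H^1_{\rm loc}\quad\text{as }|t|\to\infty.
\end{equation}

\begin{proposition}[Endpoint Strichartz estimates, \cite{KT98}]\label{prop:str}
For every interval $I$ and $t_1\in I$,
\[
\Bigl\|e^{i(t-t_1)\Delta}f+\int_{t_1}^te^{i(t-s)\Delta}G(s)\dd s\Bigr\|_{L^\infty_tL^2_x\cap L^2_tL^{2^*}_x(I)}
\lesssim\|f\|_2+\|G\|_{L^2_tL^{2_*}_x(I)}.
\]
\end{proposition}

\begin{proposition}[Cauchy theory, \cite{K87,C03}]\label{prop:cauchy}
For each $u_0\in H^1$, equation \eqref{eq:nls} has a solution $u\in C(\R;H^1)$, which is unique among distributional solutions in $L^\infty_{\rm loc}(\R;H^1)$. It conserves $M$ and $E$, and $\nabla u\in L^2_{\rm loc}(\R;L^{2^*})$. If $a$ is real and smooth, with bounded derivatives of orders one to four, then $J_a(t)=\int\nabla a\cdot\Ima(\bar u\nabla u)\dd x$ satisfies
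\begin{equation}\label{eq:virial}
J_a'=\int\Bigl(2\nabla^2a(\nabla u,\nabla\bar u)-\frac12\Delta^2a\,|u|^2+\frac{p-1}{p+1}\Delta a\,|u|^{p+1}-\nabla a\cdot\nabla V|u|^2\Bigr)\dd x.
\end{equation}
\end{proposition}

\begin{proposition}[Scattering without potential, \cite{GV85}]\label{prop:GV}
If $V=0$, then every $H^1$ solution $v$ satisfies $\|v(t)-e^{it\Delta}v_+\|_{H^1}\to0$ as $t\to\infty$. In particular, $v_+=0$ implies $v=0$.
\end{proposition}

\begin{lemma}[Weak limits]\label{lem:weak}
Let $u_n$ be $A$-bounded solutions, and let either $x_n\equiv0$ or $|x_n|\to\infty$. Along a subsequence, $u_n(t,\cdot+x_n)\to v(t)$ for every $t$, weakly in $H^1$ and strongly in $L^r_{\rm loc}$ for $r<2^*$. The limit $v$ solves \eqref{eq:nls} in the first case, and \eqref{eq:nls} with $V=0$ in the second.
\end{lemma}

\begin{proof}
The derivatives $\partial_tu_n$ are bounded in $L^\infty_tH^{-1}_x$, so the theorems of Arzel\`a--Ascoli and Rellich give the convergence. The limit lies in $L^\infty_tH^1_x$ and solves the stated equation in distributions. By uniqueness it is the solution given by Proposition~\ref{prop:cauchy}.
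\end{proof}

\begin{lemma}[Duhamel formulas from infinity]\label{lem:duhamel}
There is $q\in[1,2)$ such that $\sup_t\|\cN(u(t))\|_q\lesssim1$ for all $A$-bounded solutions, and such that $\beta:=d(\frac1q-\frac12)$ satisfies $\beta>1$, with $\beta>2$ if $d\ge5$. The states $u_\pm$ exist, and
\begin{equation}\label{eq:duhamel}
u(t)-e^{it\Delta}u_\pm=\pm i\lim_{T\to\infty}\int_0^Te^{\mp i\tau\Delta}\cN(u(t\pm\tau))\dd\tau\quad\text{weakly in }H^1.
\end{equation}
If $u$ is trapped, then $u_+=u_-=0$.
\end{lemma}

\begin{proof}
For $d=3,4$ we have $V\in L^2$ and $2<p<2^*$, so $q=1$ works. For $d\ge5$, choose $s\in(2,d/2)$ so close to $d/2$ that $V\in L^s$ and $2<s(p-1)<2^*$, and let $\frac1q=\frac12+\frac1s$. Then $\beta=d/s>2$.

For a Schwartz function $\phi$, the derivative of $\langle u(t),e^{it\Delta}\phi\rangle$ is bounded by $\|\cN(u(t))\|_q\|e^{it\Delta}\phi\|_{q'}\lesssim_\phi\langle t\rangle^{-\beta}$, which is integrable. Since $u$ is bounded in $H^1$, the weak limits exist, and \eqref{eq:duhamel} follows from Duhamel's formula. If $u$ is trapped, then $\langle\nabla u(t),\nabla e^{it\Delta}\phi\rangle\to0$ by \eqref{eq:freedecay}. Hence $\nabla u_\pm=0$, and so $u_\pm=0$.
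\end{proof}

\section{Absence of concentration at spatial infinity}\label{sec:conc}

We shall need estimates both for a single solution and uniformly over families of trapped solutions. To cover both cases, fix $A>0$ and $\psi\in H^1$, and let $\cF=\cF(A,\psi)$ be the set of $A$-bounded solutions with $u_+=\psi$. Define
\begin{equation}\label{eq:omega}
\omega(R)=\sup_{u\in\cF}\,\sup_{t\in\R}\,\bigl\||V|+|u(t)|^{p-1}\bigr\|_{L^{d/2}(|x|\ge R)}.
\end{equation}

\begin{proposition}\label{prop:conc}
We have $\omega(R)\to0$ as $R\to\infty$.
\end{proposition}

\begin{proof}
Let $Q=[0,1]^d$. We claim that $\|u(t)\|_{L^2(y+Q)}\to0$ as $|y|\to\infty$, uniformly for $u\in\cF$ and $t\in\R$. Otherwise there are $u_n\in\cF$, $t_n\in\R$ and $|x_n|\to\infty$ with $\|u_n(t_n)\|_{L^2(x_n+Q)}\ge c>0$. By Lemma~\ref{lem:weak}, a subsequence of $u_n(t_n+t,x_n+x)$ converges to a nonzero solution $v$ of the equation with $V=0$.

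Let $\phi$ be a Schwartz function and let $T\ge1$. Pair \eqref{eq:duhamel}, at time $t_n+T$, with $e^{iT\Delta}\phi(\cdot-x_n)$. The dispersive estimate gives
\[
\bigl|\langle u_n(t_n+T,\cdot+x_n),e^{iT\Delta}\phi\rangle-\langle e^{it_n\Delta}\psi(\cdot+x_n),\phi\rangle\bigr|
\lesssim\int_T^\infty\tau^{-\beta}\dd\tau\,\|\phi\|_q.
\]
The second pairing tends to zero. Along subsequences with $|t_n|\to\infty$ this follows from \eqref{eq:freedecay}, and along subsequences with $t_n$ convergent it follows from $|x_n|\to\infty$. Therefore $|\langle v(T),e^{iT\Delta}\phi\rangle|\lesssim T^{1-\beta}\|\phi\|_q$, which shows that $v_+=0$. This contradicts Proposition~\ref{prop:GV} and proves the claim.

On each unit cube $Q'$ we have $\|u\|_{L^{2+4/d}(Q')}^{2+4/d}\lesssim\|u\|_{L^2(Q')}^{4/d}\|u\|_{H^1(Q')}^2$. Summing over the lattice cubes that meet $\{|x|\ge R\}$ shows that $\|u(t)\|_{L^{2+4/d}(|x|\ge R)}\to0$ uniformly. Interpolation with the bounds in $L^2$ and $L^{2^*}$ gives the same conclusion in $L^{d(p-1)/2}$. Finally, $V\in L^{d/2}$.
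\end{proof}

\section{The exterior estimate}\label{sec:ext}

In this section $u\in\cF(A,\psi)$. We work in the direction $e_1$. Neither \eqref{eq:V} nor $\omega$ is affected by rotations, so all results hold in every direction with the same constants. Put
\[
\kappa=\frac1{d+2},\qquad\sigma=1-\kappa.
\]
Fix $\rho\in C^\infty(\R;[0,1])$ with $\rho=0$ on $(-\infty,1]$ and $\rho=1$ on $[2,\infty)$. For $\nu>0$, let $\Pi_\nu^\pm$ be the Fourier multiplier with symbol $\rho(\pm\xi_1/\nu)$, and let $\Pi^0_\nu=1-\Pi_\nu^+-\Pi_\nu^-$. On a half-space $\{x_1\ge a\}$, the operator $\Pi^+_\nu$ selects outgoing waves and $\Pi^-_\nu$ selects incoming waves.

\begin{theorem}[Exterior estimate]\label{thm:ext}
There is $R_0=R_0(A,\psi)\ge1$ such that, for $R\ge R_0$, $\nu=4R^{-\sigma}$, $u\in\cF$ and $t_0\in\R$,
\begin{equation}\label{eq:ext}
\bigl\|\partial_1\bigl(u(t_0)-\Pi_\nu^+e^{it_0\Delta}u_+-\Pi^-_\nu e^{it_0\Delta}u_-\bigr)\bigr\|_{L^2(x_1\ge4R)}\lesssim\omega(R)+R^{-\kappa/2}.
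\end{equation}
\end{theorem}

\subsection{The decomposition and its nonstationary estimate}

\begin{lemma}[Multiplier bounds]\label{lem:mult}
The operators $\Pi^\pm_\nu$ are bounded on $L^2$ and on $L^{2^*}$, uniformly in $\nu$. Moreover,
\[
\|\Pi_\nu^0\partial_1f\|_2\lesssim\nu\|f\|_2,\qquad
\|\Pi_\nu^0\partial_1f\|_{2^*}\lesssim\nu^{1+1/d}\|f\|_{H^1}.
\]
\end{lemma}

\begin{proof}
The first assertion is Mikhlin's theorem in the variable $x_1$. The Fourier transform of $g=\Pi^0_\nu\partial_1f$ is supported in $|\xi_1|\le2\nu$. Hence $\|g\|_2\lesssim\nu\|f\|_2$, $\|\partial_1g\|_2\lesssim\nu^2\|f\|_2$, and $\|\partial_jg\|_2\lesssim\nu\|\partial_jf\|_2$ for $j\ge2$. Now use $\|g\|_{2^*}\lesssim\prod_j\|\partial_jg\|_2^{1/d}$, which is Sobolev's inequality optimized over dilations of the individual coordinates.
\end{proof}

The next lemma is a half-space version of the kernel estimate in \cite[Section~4]{Liu26}.

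\begin{lemma}[Nonstationary estimate]\label{lem:kernel}
Let $\nu,h>0$, $\tau\ge0$ and $a\in\R$. If $f\in L^2$ is supported in $\{x_1\le a+\nu\tau\}$, then for integers $0\le j\le3$ and $m\ge4$,
\begin{equation}\label{eq:kernel}
\|\partial_1^j\Pi_\nu^\pm e^{\mp i\tau\Delta}f\|_{L^2(x_1\ge a+h)}\lesssim_m\nu^j(\nu h+\nu^2\tau)^{-m}\|f\|_2.
\end{equation}
\end{lemma}

\begin{proof}
Complex conjugation exchanges the two signs, so we treat the upper one. The propagator in $(x_2,\dots,x_d)$ is unitary and does not change supports in $x_1$. We may therefore argue in one dimension.

Write $\rho(\xi/\nu)=\sum_{\mu}b(\xi/\mu)$, where $\mu=\nu,2\nu,4\nu,\dots$ and $b(\zeta)=\rho(\zeta)-\rho(\zeta/2)$ is supported in $[1,4]$. The piece with index $\mu$ has kernel
\[
\frac{\mu^{1+j}}{2\pi}\int e^{i\Phi(\zeta)}(i\zeta)^jb(\zeta)\dd\zeta,\qquad\Phi(\zeta)=\mu(x-y)\zeta+\mu^2\tau\zeta^2.
\]
For $x\ge a+h$ and $y\le a+\nu\tau$, the quantity $r=x-y+\nu\tau$ is at least $h$. On $[1,4]$ we have
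\[
\Phi'\ge\mu r+\mu^2\tau,\qquad0\le\Phi''\le2\Phi',\qquad\Phi'''=0.
\]
After $m+1$ integrations by parts, the kernel is $O(\mu^{1+j}(\mu r+\mu^2\tau)^{-m-1})$. By Schur's test, this piece has norm $O(\mu^j(\mu h+\mu^2\tau)^{-m})$. Since $m>j$, the sum over $\mu$ gives \eqref{eq:kernel}.
\end{proof}

\subsection{The interior and exterior terms}

Fix $R\ge1$ and $t_0\in\R$, and define
\[
L(t)=\bigl(R^{1+\sigma}+|t-t_0|\bigr)^{1/(1+\sigma)},\qquad\nu(t)=4L(t)^{-\sigma}.
\]
Then $L\ge R$, $|L'|\le1$ and $\nu\le4$. Since $L$ is a concave increasing function of $|t-t_0|$,
\begin{equation}\label{eq:tangent}
L(t\pm\tau)\le L(t)+\tfrac14\nu(t)\tau\qquad(t\in\R,\ \tau\ge0).
\end{equation}
On either side of $t_0$ we have $|\mathrm dt|=(1+\sigma)L^\sigma|\mathrm dL|$. Because $\sigma(1+\frac2d)=1+\frac1d$, it follows that
\begin{equation}\label{eq:integrals}
\int_\R L(t)^{-2}\dd t\lesssim R^{-\kappa},\qquad\int_\R\nu(t)^{2+2/d}\dd t\lesssim1.
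\end{equation}
These two conditions dictate the choice of $\sigma$.

For $1\le\lambda\le2$ and $0<\theta\le1$, set
\[
\chi(t,x)=\rho\Bigl(1+\frac{x_1-\lambda L(t)}{\theta L(t)}\Bigr),\qquad
H(t)=\{x_1\ge(\lambda+2\theta)L(t)\},\qquad z=\chi u.
\]
Thus $\chi=0$ for $x_1\le\lambda L$ and $\chi=1$ for $x_1\ge(\lambda+\theta)L$. In particular $z=u$ on $H(t)$. We have $\|z(t)\|_{H^1}\lesssim\theta^{-1}$ and
\[
(i\partial_t+\Delta)z=G:=\chi\cN(u)+\cC,\qquad
\cC=\partial_1\bigl(2(\partial_1\chi)u\bigr)+(i\partial_t\chi-\partial_1^2\chi)u.
\]
The commutator $\cC$ is the only trace of the interior region.

Let $t\in I=[t_1,t_2]$. We compute the outgoing part of $z(t)$ from time $t_2$ and the incoming part from time $t_1$. With all multipliers taken at $\nu=\nu(t)$, this gives
\begin{equation}\label{eq:split}
\begin{split}
\partial_1z(t)={}&\Pi^0\partial_1z(t)+\Pi^+e^{i(t-t_2)\Delta}\partial_1z(t_2)+\Pi^-e^{i(t-t_1)\Delta}\partial_1z(t_1)\\
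&+i\Pi^+\int_t^{t_2}e^{i(t-s)\Delta}\partial_1G(s)\dd s-i\Pi^-\int_{t_1}^te^{i(t-s)\Delta}\partial_1G(s)\dd s.
\end{split}
\end{equation}
From now on $m=3d+7$, so that $\kappa(m-1)=3$.

\begin{lemma}[Interior term]\label{lem:inner}
For every $t\in\R$,
\[
\int_0^\infty\bigl\|\Pi^\pm_{\nu(t)}e^{\mp i\tau\Delta}\partial_1\cC(t\pm\tau)\bigr\|_{H^1(H(t))}\dd\tau\lesssim\theta^{-m-1}L(t)^{-1}.
\]
\end{lemma}

\begin{proof}
Write $\cC=\partial_1f_1+f_2$ as above. The functions $f_1,f_2$, and their first derivatives in $x_2,\dots,x_d$, are $O(\theta^{-2})$ in $L^2$. By \eqref{eq:tangent} and $\lambda+\theta\le3$, at time $t\pm\tau$ they are supported in
\[
\{x_1\le(\lambda+\theta)L(t)+\nu(t)\tau\}.
\]
Apply Lemma~\ref{lem:kernel} with $a=(\lambda+\theta)L(t)$ and $h=\theta L(t)$, placing all derivatives in $x_1$ on the kernel. There are at most three of them. The integrand is then $O(\theta^{-2}(\nu h+\nu^2\tau)^{-m})$. Since $\nu h=4\theta L(t)^\kappa$, its integral is
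\[
O\bigl(\theta^{-2}\nu^{-2}(\nu h)^{1-m}\bigr)=O\bigl(\theta^{-m-1}L(t)^{2\sigma-3}\bigr),
\]
and $2\sigma-3\le-1$.
\end{proof}

To estimate the exterior term, define
\[
X_\lambda(I)=\Bigl(\int_I\|\partial_1u(t)\|_{L^{2^*}(x_1\ge\lambda L(t))}^2\dd t\Bigr)^{1/2}.
\]

\begin{lemma}[Exterior term]\label{lem:outer}
For every interval $I$,
\[
\|\partial_1(\chi\cN(u))\|_{L^2_tL^{2_*}_x(I)}\lesssim\omega(R)X_\lambda(I)+\theta^{-1}R^{-\kappa/2}.
\]
\end{lemma}

\begin{proof}
With $U=|V|+|u|^{p-1}$,
\[
|\partial_1(\chi\cN(u))|\le p\chi U|\partial_1u|+\chi|\nabla V||u|+|\partial_1\chi|U|u|.
\]
We use H\"older's inequality with $\frac1{2_*}=\frac2d+\frac1{2^*}$. Since $\chi$ is supported in $\{x_1\ge\lambda L\}\subset\{|x|\ge R\}$, the first term contributes at most $p\,\omega(R)X_\lambda(I)$. For the other two, note that
\[
\|\nabla V\|_{L^{d/2}(|x|\ge L)}\lesssim L^{-1},\qquad|\partial_1\chi|\lesssim(\theta L)^{-1},\qquad\|U\|_{d/2}+\|u\|_{2^*}\lesssim1.
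\]
So these terms are $O(\theta^{-1}L(t)^{-1})$ in $L^{2_*}_x$, and \eqref{eq:integrals} finishes the proof.
\end{proof}

\begin{proposition}[Exterior Strichartz bound]\label{prop:X}
There is $R_0=R_0(A,\psi)\ge1$ such that $X_2(\R)\lesssim1$ for all $R\ge R_0$, $t_0\in\R$ and $u\in\cF$.
\end{proposition}

\begin{proof}
Let $I$ be a compact interval. Take the $L^{2^*}(H(t))$ norm of \eqref{eq:split}, and then the $L^2$ norm over $t\in I$. The left side becomes $X_{\lambda+2\theta}(I)$. The terms on the right are estimated as follows.

The term with $\Pi^0$ is $O(\theta^{-1})$, by Lemma~\ref{lem:mult} and \eqref{eq:integrals}. In the two free terms and the two integrals of $\partial_1(\chi\cN(u))$, we discard $\Pi^\pm_{\nu(t)}$ at each fixed $t$ by Lemma~\ref{lem:mult}. Proposition~\ref{prop:str} and Lemma~\ref{lem:outer} then bound these terms by $C\theta^{-1}+C\omega(R)X_\lambda(I)$. The integrals of $\partial_1\cC$ are $O(\theta^{-m-1})$, by Sobolev's inequality on a half-space, Lemma~\ref{lem:inner} and \eqref{eq:integrals}. Altogether,
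\[
X_{\lambda+2\theta}(I)\le C\theta^{-m-1}+C\omega(R)X_\lambda(I),
\]
with $C$ independent of $\lambda,\theta,R,t_0,I$ and $u$.

Choose $\lambda=1+2^{-k-1}$ and $\theta=2^{-k-2}$ for $k\ge0$. The numbers $Y_k=X_{1+2^{-k}}(I)$ satisfy
\[
Y_k\le C_12^{(m+1)k}+C_1\omega(R)Y_{k+1},
\]
with $C_1$ independent of $k$. By Proposition~\ref{prop:conc} we can choose $R_0$ with $C_1\omega(R_0)\le2^{-m-2}$. For $R\ge R_0$, iteration gives
\[
Y_0\le C_1\sum_{k<n}2^{-k}+2^{-(m+2)n}Y_n.
\]
Since $Y_n\le\|\nabla u\|_{L^2_tL^{2^*}_x(I)}<\infty$ for all $n$, we conclude that $Y_0\le2C_1$. This bound does not depend on $I$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ext}}

Use \eqref{eq:split} with $\lambda=2$, $\theta=1$, $t=t_0$ and $I=[t_0-T,t_0+T]$. Then $H(t_0)=\{x_1\ge4R\}$ and $\nu(t_0)=\nu$. We estimate in $L^2(H(t_0))$.

The term with $\Pi^0$ is $O(R^{-\sigma})$. The integrals of $\partial_1\cC$ are $O(R^{-1})$ by Lemma~\ref{lem:inner}. The integrals of $\partial_1(\chi\cN(u))$ are $O(\omega(R)+R^{-\kappa/2})$ by Proposition~\ref{prop:str}, Lemma~\ref{lem:outer} and Proposition~\ref{prop:X}. Hence, uniformly in $T$,
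\[
\Bigl\|\partial_1u(t_0)-\sum_\pm\partial_1\Pi_\nu^\pm e^{\mp iT\Delta}z(t_0\pm T)\Bigr\|_{L^2(H(t_0))}\lesssim\omega(R)+R^{-\kappa/2}.
\]
By \eqref{eq:tangent}, the function $(u-z)(t_0\pm T)$ is supported in $\{x_1\le3R+\nu T\}$. Lemma~\ref{lem:kernel}, with $a=3R$ and $h=R$, shows that replacing $z$ by $u$ in the last display causes an error that vanishes as $T\to\infty$. Finally, $e^{\mp iT\Delta}u(t_0\pm T)\rightharpoonup e^{it_0\Delta}u_\pm$ in $H^1$. Weak lower semicontinuity of the norm gives \eqref{eq:ext}.\qed

\section{Kinetic-energy localization and virial estimates}\label{sec:kin}

\subsection{Kinetic-energy localization}

\begin{theorem}[Kinetic-energy localization]\label{thm:kin}
There is a function $\delta(R)$, depending only on $A,\psi,d,p,V$ and tending to zero as $R\to\infty$, such that every $u\in\cF(A,\psi)$ satisfies
\begin{equation}\label{eq:kin}
\limsup_{t\to\infty}\|\nabla w(t)\|_{L^2(|x|\ge R)}\le\delta(R).
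\end{equation}
If $u_+=u_-=0$, then \eqref{eq:kin} holds with $\sup_{t\in\R}$ in place of $\limsup_{t\to\infty}$.
\end{theorem}

\begin{proof}
Let $R\ge R_0$ and $\nu=4R^{-\sigma}$. For every $f\in H^1$,
\begin{equation}\label{eq:incoming}
\|\partial_1\Pi^-_\nu e^{it\Delta}f\|_{L^2(x_1\ge4R)}\to0\quad\text{as }t\to\infty.
\end{equation}
This follows from Lemma~\ref{lem:kernel} when $f$ has compact support, and by density in general. The function $\partial_1w(t)$ differs from the function estimated in \eqref{eq:ext} by
\[
\partial_1\Pi_\nu^-e^{it\Delta}(u_--u_+)-\partial_1\Pi^0_\nu e^{it\Delta}u_+.
\]
The first term is covered by \eqref{eq:incoming}, and the second is $O(\nu)$ in $L^2$. Thus, for every unit vector $e$,
\[
\limsup_{t\to\infty}\|\partial_ew(t)\|_{L^2(x\cdot e\ge4R)}\lesssim\omega(R)+R^{-\kappa/2}.
\]
If $u_\pm=0$, both terms vanish and the bound holds for every $t$.

When $|x|\ge8R$, the set $\{e:x\cdot e\ge4R\}$ contains a spherical cap of fixed size. Therefore
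\[
|\zeta|^2\lesssim\int_{S^{d-1}}\mathbf1_{x\cdot e\ge4R}\,|e\cdot\zeta|^2\dd e\qquad(\zeta\in\C^d,\ |x|\ge8R).
\]
Take $\zeta=\nabla w(t,x)$ and integrate in $x$. Since $w$ is bounded in $H^1$, Fatou's lemma allows us to move the $\limsup$ inside the integral over $e$. This proves the theorem, with $\delta(8R)=C(\omega(R)+R^{-\kappa/2})$ for $R\ge R_0$.
\end{proof}

The potential energy is localized as a consequence. Applying the Gagliardo--Nirenberg inequality to $\rho(|x|/R)f$ gives, with $\alpha=d(\frac12-\frac1{p+1})\in(0,1)$,
\begin{equation}\label{eq:pot}
\|f\|_{L^{p+1}(|x|\ge2R)}\lesssim\|f\|_2^{1-\alpha}\bigl(\|\nabla f\|_{L^2(|x|\ge R)}+R^{-1}\|f\|_2\bigr)^\alpha.
\end{equation}

\subsection{The energy bound and compactness}

Fix a real $a\in C_c^\infty$ with $a(x)=|x|^2$ for $|x|\le1$, and let $a_R(x)=R^2a(x/R)$. Then $|\nabla a_R|\lesssim|x|$, $|\nabla^2a_R|\lesssim1$ and $|\Delta^2a_R|\lesssim R^{-2}$.

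\begin{proposition}[Universal energy bound]\label{prop:energy}
There is a universal $C_0$ such that $\|\nabla f\|_2+\|f\|_{p+1}\le C_0$ for all $f\in K$.
\end{proposition}

\begin{proof}
Let $v$ be trapped. We write $o_R(1)$ for quantities that tend to zero as $R\to\infty$, uniformly in $t$, at a rate that may depend on $v$. By \eqref{eq:virial}, \eqref{eq:pot} and \eqref{eq:Vform},
\begin{align*}
J_{a_R}'&\ge4\|\nabla v\|_2^2+\frac{2d(p-1)}{p+1}\|v\|_{p+1}^{p+1}-C\|v\|_{p+1}^2-o_R(1)\\
&\ge8E(v)+\frac{2d(p-1)-8}{p+1}\|v\|_{p+1}^{p+1}-C'\|v\|_{p+1}^2-o_R(1),
\end{align*}
where $C$ and $C'$ are universal. Since $d(p-1)>4$, it follows that $J_{a_R}'\ge8E(v)-C''-o_R(1)$ with $C''$ universal. For fixed $R$ the function $J_{a_R}$ is bounded on $\R$, so its derivative cannot have a positive lower bound. Letting $R\to\infty$ gives $8E(v)\le C''$. The conclusion now follows from \eqref{eq:Vform} and the definition of $E$.
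\end{proof}

Before stating the compactness result, we record that every solution satisfies
\begin{equation}\label{eq:decouple}
M(w(t))\to M(u)-M(u_+),\qquad E(w(t))\to E(u)-\tfrac12\|\nabla u_+\|_2^2\qquad(t\to\infty).
\end{equation}
For the mass and the kinetic energy this follows from $e^{-it\Delta}u(t)\rightharpoonup u_+$. For the other terms it follows from \eqref{eq:freedecay} and \eqref{eq:Vform}.

\begin{proposition}[Compactness]\label{prop:compact}
Let $\mu\ge0$, and let $f_n$ be a sequence of one of the following types:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $f_n=w(t_n)$, where $u$ is a solution with $M(u)\le\mu$ and $t_n\to\infty$;
\item $f_n\in K_\mu$.
\end{enumerate}
Then a subsequence converges, weakly in $H^1$ and strongly in $\dot H^1\cap L^{p+1}$, to some $f\in K_\mu$.
\end{proposition}

\begin{proof}
\textit{Step 1: the weak limit.}
In case (a), set $u_n(t)=u(t_n+t)$ and $w_n(t)=w(t_n+t)$. In case (b), let $u_n=w_n$ be the solution with data $f_n$. By Proposition~\ref{prop:energy} and Lemma~\ref{lem:duhamel}, the solutions in case (b) belong to $\cF(A,0)$ for some $A=A(\mu)$, and both of their radiation states vanish. After passing to a subsequence, in both cases we have, for every $t$,
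\begin{gather}
u_n(t)-w_n(t)\to0\ \text{in }H^1_{\rm loc},\qquad E(w_n(t))\to E_\infty,\label{eq:c1}\\
\limsup_{n\to\infty}\|\nabla w_n(t)\|_{L^2(|x|\ge R)}\le\delta(R),\label{eq:c2}
\end{gather}
where $E_\infty$ and $\delta$ do not depend on $t$. Here we used \eqref{eq:freedecay}, \eqref{eq:decouple} and Theorem~\ref{thm:kin}.

By Lemma~\ref{lem:weak}, we may assume that $u_n(t)$ and $w_n(t)$ converge weakly to $v(t)$ for every $t$, where $v$ is a solution with $M(v)\le\mu$. By \eqref{eq:c2}, $\|\nabla v(t)\|_{L^2(|x|\ge R)}\le\delta(R)$ for all $t$, so $v$ is trapped. By \eqref{eq:pot} and local compactness, $w_n(t)\to v(t)$ in $L^{p+1}$. In view of \eqref{eq:Vform} and \eqref{eq:c1}, for every $t$ we then have
\begin{equation}\label{eq:defect}
\tfrac12\|\nabla(w_n(t)-v(t))\|_2^2\to E_\infty-E(v).
\end{equation}
The right side is independent of $t$. It remains to show that it is zero.

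\textit{Step 2: the energy defect vanishes.}
Consider the bounded Hermitian form
\[
\cH(g)=\int_0^1\!\!\int\nabla^2a_R(\nabla g,\nabla\bar g)\dd x\dd t.
\]
Integrate \eqref{eq:virial} over $[0,1]$ with the weight $a_R$, for $u_n$ and for $v$. The weight has compact support. Hence, by Lemma~\ref{lem:weak} and dominated convergence, the boundary terms and all terms without derivatives converge as $n\to\infty$. It follows that $\cH(u_n)\to\cH(v)$. Since $u_n\rightharpoonup v$ in $L^2(0,1;H^1)$, we get $\cH(u_n-v)\to0$, and then $\cH(w_n-v)\to0$ by \eqref{eq:c1}.

On the other hand,
\[
2\int_0^1\|\nabla g\|_2^2\dd t\le\cH(g)+C\int_0^1\|\nabla g\|_{L^2(|x|\ge R)}^2\dd t.
\]
Take $g=w_n-v$ and let $n\to\infty$. By \eqref{eq:c2}, \eqref{eq:defect} and Fatou's lemma,
\[
0\le E_\infty-E(v)\lesssim\delta(R)^2.
\]
As $R$ is arbitrary, $E_\infty=E(v)$. Now \eqref{eq:defect} at $t=0$ proves the proposition with $f=v(0)$.
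\end{proof}

\subsection{The mass bound in dimensions five and higher}

\begin{lemma}[Low frequencies]\label{lem:lowfreq}
Let $d\ge5$, let $u$ be $A$-bounded, and let $\beta>2$ be as in Lemma~\ref{lem:duhamel}. Then
\[
\limsup_{t\to\infty}\|P_{\le N}w(t)\|_2\lesssim N^{\beta-2}\qquad(N>0).
\]
If $u$ is trapped, the same bound holds for $\sup_t\|P_{\le N}u(t)\|_2$. Consequently, for $d\ge5$ the convergence in Proposition~\ref{prop:compact} is strong in $H^1$.
\end{lemma}

\begin{proof}
Let $P=P_{\le N}$ and $w_-(t)=u(t)-e^{it\Delta}u_-$. By the dispersive and Bernstein inequalities, the norm of $P^2e^{i\tau\Delta}:L^q\to L^{q'}$ is $O(\min(N^{2\beta},|\tau|^{-\beta}))$. Insert the two formulas \eqref{eq:duhamel} into an inner product, taking the weak limits one after the other. This gives
\[
|\langle Pw(t),Pw_-(t)\rangle|\lesssim\int_0^\infty\!\!\int_0^\infty\min\bigl(N^{2\beta},(\tau+\tau')^{-\beta}\bigr)\dd\tau\dd\tau'\lesssim N^{2\beta-4}.
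\]
The inner product equals $\|Pw(t)\|_2^2+\langle e^{-it\Delta}w(t),P^2(u_+-u_-)\rangle$. The last term tends to zero as $t\to\infty$, and it vanishes identically if $u$ is trapped. This proves both bounds.

For the final assertion, use $\|f_n-f\|_2\lesssim\|Pf_n\|_2+\|Pf\|_2+N^{-1}\|\nabla(f_n-f)\|_2$. Let $n\to\infty$, and then $N\to0$.
\end{proof}

\begin{proposition}[Universal mass bound]\label{prop:mass}
If $d\ge5$, there is a universal $\mu_0$ such that $K=K_{\mu_0}$.
\end{proposition}

\begin{proof}
Let $v$ be trapped. Its orbit lies in $K_{M(v)}$, which is compact in $H^1$ by Proposition~\ref{prop:compact} and Lemma~\ref{lem:lowfreq}. Hence $\sup_t\|v(t)\|_{L^2(|x|\ge R/2)}=o_R(1)$.

Choose a smooth radial convex function $b$ with $b(x)=|x|^4$ for $|x|\le1$ and $\partial_r^2b=0$ for $|x|\ge2$. Let $b_R(x)=R^4b(x/R)$. Everywhere we have $\nabla^2b_R\ge0$, $|\nabla b_R|\lesssim|x|^3$ and $|\Delta^2b_R|\lesssim1$. For $|x|\le R$ we have
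\[
\nabla^2b_R(\nabla v,\nabla\bar v)\ge12|x\cdot\nabla v|^2,\qquad\Delta^2b_R=8d(d+2).
\]
By convexity, the kinetic term in $|x|>R$ and the whole nonlinear term of \eqref{eq:virial} are nonnegative. Dropping them and using \eqref{eq:V}, we obtain
\[
J_{b_R}'\ge24\int_{|x|\le R}|x\cdot\nabla v|^2\dd x-4d(d+2)M(v)-C\int\langle x\rangle^{-\eta}|v|^2\dd x-o_R(1),
\]
with $C$ universal.

Let $\zeta(x)=1-\rho(2|x|/R)$, which equals one for $|x|\le R/2$ and vanishes for $|x|\ge R$. Expanding $\int\zeta|x\cdot\nabla v+\frac d2v|^2\dd x\ge0$ and integrating by parts gives the local Hardy inequality
\[
\int\zeta|x\cdot\nabla v|^2\dd x\ge\frac{d^2}4\int\zeta|v|^2\dd x+\frac d2\int(x\cdot\nabla\zeta)|v|^2\dd x=\frac{d^2}4M(v)-o_R(1).
\]
Next, split the integral of $\langle x\rangle^{-\eta}|v|^2$ at a large universal radius, and apply H\"older's inequality and Proposition~\ref{prop:energy} inside. This shows that $C\int\langle x\rangle^{-\eta}|v|^2\dd x\le M(v)+C'$ with $C'$ universal. Since $6d^2-4d(d+2)=2d(d-4)$, we arrive at
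\[
J_{b_R}'\ge\bigl(2d(d-4)-1\bigr)M(v)-C'-o_R(1).
\]
For fixed $R$, the function $J_{b_R}$ is bounded on $\R$. Letting $R\to\infty$ as before, and using $2d(d-4)\ge10$, we conclude that $9M(v)\le C'$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{The attractor theorems}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Part (i) is Proposition~\ref{prop:energy}, and part (ii) is case (b) of Proposition~\ref{prop:compact}. If (iii) failed, there would be times $t_n\to\infty$ at which $w(t_n)$ keeps a fixed positive $\dot H^1$ distance from $K_{M(u)}$. This contradicts case (a) of Proposition~\ref{prop:compact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
By Proposition~\ref{prop:mass}, $K=K_{\mu_0}$. By Lemma~\ref{lem:lowfreq}, both cases of Proposition~\ref{prop:compact} give strong convergence in $H^1$. Case (b) shows that $K$ is compact, and case (a) shows that $\dist_{H^1}(w(t),K)\to0$. Every orbit in the invariant set $K$ is therefore precompact. Conversely, a solution whose orbit is precompact in $H^1$ is trapped.
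\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rad}]
By Proposition~\ref{prop:compact}, there are $t_n\to\infty$ and $f\in K$ with $w(t_n)\to f$ in $\dot H^1\cap L^{p+1}$. By \eqref{eq:decouple} and \eqref{eq:Vform}, $E(u)-\frac12\|\nabla u_+\|_2^2=E(f)$, and $|E(f)|$ is universally bounded by Proposition~\ref{prop:energy}. If $d\ge5$, the convergence also holds in $L^2$, so $M(u)-M(u_+)=M(f)\le\mu_0$.
\end{proof}

\subsection{The obstruction in dimensions three and four}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
For $\varepsilon>0$, the functional $E+\frac\varepsilon2M$ is coercive on $H^1$ by \eqref{eq:Vform}, and it is weakly lower semicontinuous. It therefore has a minimizer $Q_\varepsilon\ge0$. The function $e^{i\varepsilon t}Q_\varepsilon$ solves \eqref{eq:nls}, so $Q_\varepsilon\in K$. Testing with a small multiple of an eigenfunction with negative eigenvalue shows that $E(Q_\varepsilon)\le-c<0$ for all small $\varepsilon$.

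Suppose that $M(Q_\varepsilon)$ stays bounded along a sequence $\varepsilon\to0$. Then a subsequence converges weakly in $H^1$ to some $Q\ge0$ with $E(Q)\le-c$ and
\[
\Delta Q=VQ+Q^p.
\]
By elliptic regularity and the strong maximum principle, $Q$ is $C^2$ and positive. Outside the support of $V$ it is subharmonic. Since $Q\in L^2$, the mean value inequality gives $Q\lesssim|x|^{-d/2}$ for large $|x|$. Hence, for large $|x|$,
\[
\Delta Q\le C|x|^{-2-2\gamma}Q,\qquad\text{where }2\gamma=\tfrac{d(p-1)}2-2>0.
\]
The function $h=|x|^{2-d}+|x|^{2-d-\gamma}$ satisfies
\[
\Delta h=\gamma(d-2+\gamma)|x|^{-d-\gamma}\ge C|x|^{-2-2\gamma}h
\]
for large $|x|$. Both $Q$ and $h$ tend to zero at infinity, so the comparison principle gives $Q\ge c'h$ outside a large ball, for some $c'>0$. But $h$ is not square integrable at infinity when $d\le4$. This contradiction shows that $M(Q_\varepsilon)\to\infty$ as $\varepsilon\to0$.
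\end{proof}

\end{document}
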